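\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[utf8]{inputenc}
\usepackage{enumerate}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}

\newcommand{\M}{\mathcal{M}}
\newcommand{\Cov}{\mathcal{L}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\St}{\mathcal{S}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Sep}{\operatorname{Sep}}

\begin{document}
\title{The sum of squares of cell complexities\\ in hyperplane arrangements and oriented matroids}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In 1994, Aronov, Matou\v{s}ek and Sharir proved that the squares of the complexities of the cells in an arrangement of $n$ hyperplanes in $\R^d$ add up to $O(n^d\log^{\lfloor d/2\rfloor-1}n)$. This left open whether a logarithmic factor is needed for $d\geq4$. We show that it is not: the sum is $O(n^d)$ in every fixed dimension, which is optimal. The same bound holds for the topes of uniform oriented matroids (OMs). It follows that any $m$ cells have $O(m^{1/2}n^{d/2})$ faces in total. The proof compresses the vertices of a cell by means of oriented matroid programs, and controls the compressed data by random sampling and the Lefschetz theorem for spheres.
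\end{abstract}

\section{Introduction}\label{sec:intro}

Arrangements of hyperplanes are among the basic structures of discrete and computational geometry. Their total size is easy to determine. It is much harder to say how this size is distributed among the cells, and in particular how many of the cells can be large at the same time.

Let $H$ be a set of $n$ hyperplanes in $\R^d$. A \emph{cell} of $H$ is the closure of a connected component of $\R^d\setminus\bigcup H$. Throughout the paper the dimension is fixed, and the constants hidden in the $O$-notation depend on $d$ only.

\begin{defi}
The \emph{complexity} $|C|$ of a cell $C$ is the number of its non-empty faces, of all dimensions. The \emph{sum of squares} of $H$ is $\sum_C|C|^2$, taken over all cells of $H$.
\end{defi}

Up to a constant factor, the sum of squares of a generic arrangement counts the pairs of vertices that lie on a common cell. It is at least the number of cells, which is $\Theta(n^d)$. A single cell can have complexity $\Theta(n^{\lfloor d/2\rfloor})$, so in even dimension one cell can contribute as much.

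\vspace{7pt}
\noindent
\textit{Example:} Choose $0\leq i\leq d/2$ and write $\R^d=(\R^2)^i\times\R^{d-2i}$. In each of the $i$ planes take $N$ lines that bound a convex $N$-gon, and on each of the other coordinate axes take $N$ points. The product arrangement has $n=(d-i)N$ hyperplanes. Among its cells are $(N-1)^{d-2i}$ products of $i$ polygons and $d-2i$ segments, each of complexity $\Theta(n^i)$. These cells alone contribute $\Theta(n^d)$ to the sum of squares. Thus cells of very different sizes can each make a contribution of order $n^d$. The question is whether an unbounded number of sizes can do so in one arrangement.

\vspace{7pt}

For $d\leq3$ the sum of squares is $O(n^d)$, as a consequence of the zone theorem \cite{ESS}. For general $d$, Aronov, Matou\v{s}ek and Sharir \cite{AMS} proved the bound
\[
O\big(n^d\log^{\lfloor d/2\rfloor-1}n\big).
\]
Aronov and Sharir \cite{AS} later gave another proof. They also showed that for $d\geq4$ any $m$ cells have total complexity $O(m^{1/2}n^{d/2}\log^{(\lfloor d/2\rfloor-2)/2}n)$. To our knowledge these are the best bounds available, and the order of the sum of squares has remained undetermined in every dimension $d\geq4$.

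The cells of an arrangement are the topes of an oriented matroid (OM) \cite{BLSWZ}, and they can be regarded as a concept class. Marc \cite{Marc} constructed unlabeled sample compression schemes for such classes. His idea is to add an objective in general position, to solve an OM program, and to name a set of topes by a few elements at the optimal solution. This needs no acyclicity of the program, so it works in every OM. In a similar way, each vertex of a tope can be named by at most $d/2$ elements; for polytopes, this halving goes back to McMullen \cite{McM} and Seidel \cite{Sei}. A pair of vertices of one tope is therefore named by at most $d$ elements. There are $O(n^d)$ such names, and the problem is to bound the number of topes that use the same name.

In the present paper we show that this number is bounded on average. We prove that the sum of squares is $O(n^d)$ for all arrangements of hyperplanes in $\R^d$ and for all uniform OMs of rank $d+1$. This also removes the logarithmic factor from the bound for $m$ cells. Besides OM programs, we use the deletion--contraction count of \cite{ESS,AMS} and the sampling method of Clarkson and Shor \cite{CS}. The new ingredient is that different topes carry linearly independent spaces of stresses, which we deduce from the Lefschetz theorem. It yields a polynomial saving for the cells of intermediate density, a role played in the plane by the bounds of Canham \cite{Can} and of Clarkson et al.\ \cite{CEGSW}.

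\section{Preliminary definitions and first results}\label{sec:prelim}

\subsection{OMs and the faces of their topes}

\noindent
\textbf{OMs:}
We refer to \cite{BLSWZ} for the theory. Let $\M=(U,\Cov)$ be an OM with covectors $\Cov\subseteq\{+,-,0\}^U$, ordered coordinatewise by $0<+$ and $0<-$. We write $X^0$ for the zero set of $X$, and $\Sep(X,Y)$ for the set of elements on which $X$ and $Y$ have opposite non-zero signs. Covectors are closed under negation and composition, and they satisfy strong elimination:
\begin{itemize}
\item[\textbf{(SE)}] if $X,Y\in\Cov$ and $e\in\Sep(X,Y)$, then some $Z\in\Cov$ has $Z_e=0$ and agrees with $X\circ Y$ outside $\Sep(X,Y)$.
\end{itemize}
We also use orthogonality: for a covector $Z$ and a circuit $D$, the products $Z_eD_e$ are either all zero or take both signs. The restriction of $\M$ to $R\subseteq U$ is denoted by $\M|R$, the contraction of an element $h$ by $\M/h$, and the set of topes by $\T(\M)$.

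\begin{defi}
A \emph{$d$-arrangement} is a uniform OM on a set $U$, of rank $\min(|U|,d+1)$.
\end{defi}

Restrictions of $d$-arrangements are $d$-arrangements. If $|U|\leq d+1$, every sign vector is a covector. If $|U|\geq d+1$, then the following hold.
\begin{itemize}
\item A non-zero covector has at most $d$ zeros, and every sign vector above it is a covector.
\item Every set of $d$ elements is the zero set of exactly two, opposite, cocircuits. We call the cocircuits \emph{vertices}. Each vertex lies below $2^d$ topes.
\item Every contraction $\M/h$ is a $(d-1)$-arrangement.
\end{itemize}

\vspace{7pt}
\noindent
\textbf{Faces:}
Let $T$ be a tope of a $d$-arrangement. For $F\subseteq U$, let $T^F$ be obtained from $T$ by setting the coordinates in $F$ to zero. The \emph{faces} of $T$ are the members of the simplicial complex
\[
K(T)=\{F\subseteq U \mid |F|\leq d,\ T^F\in\Cov\}.
\]
Geometrically, a face with $a$ elements is a face of codimension $a$ of the cell $T$. Let $\varphi_a(T)$ be the number of faces with $a$ elements, and let $\varphi(T)=|K(T)|$. If $F\subseteq R$ is a face of $T$, then it is a face of the tope $T|R$ of $\M|R$.

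Assume that $|U|\geq d+1$. Then $K(T)$ is a simplicial $(d-1)$-sphere, because its barycentric subdivision is the order complex of the open interval $(0,T)$ in $\Cov$; see \cite[Theorem 4.3.5]{BLSWZ}. The number $\varphi_d(T)$ counts the vertices below $T$. Since $K(T)$ is pure,
\begin{equation}\label{eq:pure}
\varphi_a(T)\leq 2^d\varphi_b(T)\qquad\text{for } 0\leq a\leq b\leq d.
\end{equation}

The quantities that we want to bound are
\[
Z_d(n)=\max_{\M}\sum_{T\in\T(\M)}\varphi(T)^2
\qquad\text{and}\qquad
z_d(n)=\max_{0\leq m\leq n}\frac{Z_d(m)}{(m+1)^d},
\]
where $\M$ ranges over the $d$-arrangements with $n$ elements.

The following claim says that faces common to two topes are cut by any element that separates the topes.

\begin{claim}\label{claim:cut}
Let $\M$ be a $d$-arrangement, let $R\subseteq U$ with $|R|\geq d+1$, and let $h\notin R$. Let $T,T'$ be topes with $T|R=T'|R=t$ and $T_h\neq T'_h$. Then $t$ is a tope of the $(d-1)$-arrangement $(\M|(R\cup h))/h$, and every $F\subseteq R$ that is a face of both $T$ and $T'$ is a face of $t$ in this $(d-1)$-arrangement.
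\end{claim}
\begin{proof}
The restrictions of $T^F$ and $(T')^F$ to $R\cup h$ are covectors that differ only at $h$. By (SE), $t^F$ is a covector of the contraction. It is non-zero because $|F|\leq d<|R|$, so it has at most $d-1$ zeros. The case $F=\emptyset$ shows that $t$ is a tope.
\end{proof}

\subsection{Oriented matroid programming and first counts}

\noindent
\textbf{OM programming:}
We first compress the vertices of a tope. We extend the OM in general position and use optimal solutions of programs, tools that also appear in \cite{Marc}. A vertex is compressed to the largest face of the cell on which it is optimal, and it is recovered by solving the program on that face.

\begin{lem}\label{lem:compress}
Let $T$ be a tope of a $d$-arrangement with at least $d+1$ elements. Then $\varphi_d(T)\leq2\sum_{a\leq d/2}\varphi_a(T)$. Consequently, $\varphi(T)=O(\varphi_{\lfloor d/2\rfloor}(T))$.
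\end{lem}
\begin{proof}
Reorient so that $T$ is positive everywhere. Add an element $g$ by the lexicographic extension $[e_1^+,\dots,e_{d+1}^+]$, for any $d+1$ distinct elements $e_i$; see \cite[Proposition 7.2.4]{BLSWZ}. The result is uniform, and $X_g=+$ for every vertex $X\leq T$. Add an element $f$ by a second lexicographic extension along $d+1$ elements, so that the OM stays uniform. Here $g$ is the plane at infinity and $f$ is the objective.

For a vertex $X\leq T$ with $B=X^0$, let $D^X$ be the circuit with support $B\cup\{g,f\}$ and $D^X_f=-$. Define
\[
\alpha(X)=\{b\in B\mid D^X_b=-\}.
\]
In the language of \cite[Chapter 10]{BLSWZ}, the circuit $D^X$ certifies that $X$ minimizes $f$ on the face $\alpha(X)$ of $T$. We show that this solution is unique, in the sense that $\alpha$ is injective.

Suppose that $X\neq X'$ are vertices below $T$ with $\alpha(X)=\alpha(X')$, and let $B,B'$ be their zero sets. Then $B\neq B'$ and $\alpha(X)\subseteq B\cap B'$. Apply (SE) to $X$, $-X'$ and $g$. This gives a covector $Z$ that is zero on $g$ and on $B\cap B'$, negative on $B\setminus B'$, and positive on $B'\setminus B$. The circuit $D^X$ is positive on the non-empty set $B\setminus B'$, so orthogonality with $D^X$ forces $Z_f=-$. The circuit $D^{X'}$ is positive on $B'\setminus B$, so orthogonality with $D^{X'}$ forces $Z_f=+$. This is a contradiction.

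Reversing the sign of $f$ shows that $X\mapsto X^0\setminus\alpha(X)$ is injective as well. Both $\alpha(X)$ and $X^0\setminus\alpha(X)$ are faces of $T$, and one of them has at most $d/2$ elements. This proves the first assertion. The second follows from \eqref{eq:pure}.
\end{proof}

\noindent
\textbf{Short names:}
By Lemma \ref{lem:compress}, it is enough to count triples $(T,F,F')$ in which $F$ and $F'$ are faces of $T$ with at most $d/2$ elements each. Put
\[
P_{a,b}(\M)=\sum_{T\in\T(\M)}\varphi_a(T)\varphi_b(T).
\]
If the two faces have fewer than $d$ elements together, the argument of \cite{ESS,AMS} gives the right bound. We include it, since we need it for OMs.

\begin{lem}\label{lem:short}
Let $d\geq2$ and assume that $z_{d-1}$ is bounded. If $a+b\leq d-1$, then $P_{a,b}(\M)=O((n+1)^d)$ for every $d$-arrangement $\M$ with $n$ elements.
\end{lem}
\begin{proof}
Let $\pi(n)$ be the maximum of $P_{a,b}$ over $d$-arrangements with $n$ elements. Let $\M$ have $n\geq d+2$ elements, and fix $h\in U$. Deleting $h$ maps the triples $(T,F,F')$ with $h\notin F\cup F'$ to triples of $\M|(U\setminus h)$. Each image has at most two preimages. If it has two, it is also a triple of $\M/h$, by Claim \ref{claim:cut}. So at most $\pi(n-1)+Z_{d-1}(n-1)$ triples avoid $h$. Every triple avoids at least $n-d+1$ elements, hence
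\[
(n-d+1)\,\pi(n)\leq n\big(\pi(n-1)+Z_{d-1}(n-1)\big).
\]
Dividing by $(n-d+1)\binom{n}{d-1}=n\binom{n-1}{d-1}$, we obtain
\[
\frac{\pi(n)}{\binom{n}{d-1}}\leq\frac{\pi(n-1)}{\binom{n-1}{d-1}}+O(1).
\]
The lemma follows by summation.
\end{proof}

When $a+b=d$, the same computation ends with a harmonic sum. This happens once in every even dimension, and it is the source of the logarithms in \cite{AMS}.

\vspace{7pt}
\noindent
\textbf{Random samples:}
A \emph{$q$-sample} is a random set $Q\subseteq U$ that contains each element independently with probability $q$. If $|U|=n$, then $\E\binom{|Q|}{i}\leq(qn)^i$ for all $i$, and therefore
\begin{equation}\label{eq:moment}
\E\,(|Q|+1)^d=O\big((qn+1)^d\big).
\end{equation}
The next lemma is an instance of the method of \cite{CS}. For vertices $X,Y$ we write $u(X,Y)=|X^0\cup Y^0|\leq2d$.

\begin{lem}\label{lem:sample}
Let $\M$ be a $d$-arrangement with $n\geq d+1$ elements, and let $0<q\leq1$. Summing over all ordered pairs of vertices,
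\[
\sum_{X,Y}q^{u(X,Y)}(1-q)^{|\Sep(X,Y)|}=O\big(z_d(n)(qn+1)^d\big).
\]
\end{lem}
\begin{proof}
The sets $X^0\cup Y^0$ and $\Sep(X,Y)$ are disjoint. So the left side is the expected number of pairs such that a $q$-sample $Q$ contains $X^0\cup Y^0$ and misses $\Sep(X,Y)$. For such a pair, choose a tope $t$ of $\M|Q$ above $(X\circ Y)|Q$. It lies above both $X|Q$ and $Y|Q$, so $X^0$ and $Y^0$ are faces of $t$. The triple $(t,X^0,Y^0)$ arises from at most four pairs. Hence there are at most $4Z_d(|Q|)\leq4z_d(n)(|Q|+1)^d$ such pairs, and \eqref{eq:moment} applies.
\end{proof}

\subsection{Stresses and cores}\label{sec:stress}

In this subsection $d=2j$ is even, $j\geq1$, and $\kappa=d\,4^j$. For a family $\G$ of $j$-sets, the \emph{shadow} $\partial\G$ consists of the $(j-1)$-sets that are contained in a member of $\G$. We write $\langle\G\rangle$ for the simplicial complex generated by $\G$ and the empty set.

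\vspace{7pt}
\noindent
\textbf{Stresses:}
Let $\K$ be the field of rational functions over $\mathbb{F}_2$ in independent variables $c_{i,e}$, where $1\leq i\leq d$ and $e\in U$. In the ring $\K[x_e\mid e\in U]$ put $\theta_i=\sum_ec_{i,e}x_e$. For a simplicial complex $\Delta$ on a subset of $U$, the face ring $\K[\Delta]$ is the quotient of this ring by the monomials whose support is not in $\Delta$. Following the approach of \cite{Lee}, we define the space of \emph{stresses} of $\Delta$ as
\[
\St(\Delta)=\Big(\big(\K[\Delta]/(\theta_1,\dots,\theta_d)\big)_j\Big)^*.
\]
Thus a stress is a linear functional on the polynomials of degree $j$ that vanishes on the multiples of the $\theta_i$ and on the monomials whose support is not in $\Delta$. In this way all stress spaces lie in one vector space. They grow with $\Delta$, and
\[
\St(\Delta_1)\cap\St(\Delta_2)=\St(\Delta_1\cap\Delta_2).
\]

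We need the following form of the Lefschetz theorem.

\begin{thm}[\cite{PP}; see also \cite{Adi,KX}]\label{thm:lef}
Let $\Delta$ be a simplicial sphere of dimension $2j-2$ on a subset of $U$, and let $A=\K[\Delta]/(\theta_1,\dots,\theta_{2j-1})$. Then multiplication by $\theta_{2j}$ maps $A_{j-1}$ onto $A_j$. Equivalently, $\St(\Delta)=0$.
\end{thm}

The cited results provide linear forms with this property over a field of characteristic two. Since the property is a rank condition, it then holds for the generic forms $\theta_i$. For $j=1$ the sphere consists of two points and the statement is immediate. If one is interested only in real hyperplanes, all our spheres are boundaries of simplicial polytopes. One can then replace $\mathbb F_2$ by $\mathbb Q$ and use Stanley's theorem \cite{Sta}.

Stress spaces are large when a family is much larger than its shadow. Indeed, every monomial of degree $j-1$ in $\K[\langle\G\rangle]$ has its support inside a member of $\partial\G$, and each member accounts for at most $4^j$ such monomials. The ring also contains $|\G|$ squarefree monomials of degree $j$. Hence
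\begin{equation}\label{eq:lower}
\dim\St(\langle\G\rangle)\geq|\G|-\kappa|\partial\G|.
\end{equation}

Part (a) of the next lemma rests on the sparsity of subcomplexes of spheres, a known consequence of the Lefschetz property \cite{Kal,Adi}. Part (b) extends it from two topes to any number of topes, and is the central point of our argument.

\begin{lem}\label{lem:indep}
Let $\M$ be a $d$-arrangement.
\begin{enumerate}[(a)]
\item Let $T\neq T'$ be topes. Let $\G$ be a family of $j$-sets, each of which is a face of both topes and consists of elements on which they agree. Then $|\G|\leq\kappa|\partial\G|$.
\item Let $R\subseteq U$ and let $t$ be a tope of $\M|R$. For every tope $T$ with $T|R=t$, let $\G_T$ be a family of $j$-element faces of $T$ that are contained in $R$. Then
\[
\sum_{T\,:\,T|R=t}\big(|\G_T|-\kappa|\partial\G_T|\big)\leq
\begin{cases}
4^j\varphi_j(t)&\text{if }|R|\geq d+1,\\
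0&\text{if }|R|\leq d.
\end{cases}
\]
\end{enumerate}
\end{lem}
\begin{proof}
In (a), let $R$ be the set on which $T$ and $T'$ agree. A family $\G$ of $j$-subsets of $R$ has $|\G|\leq|R|\,|\partial\G|$. This settles both parts when $|R|\leq d$, so we assume that $|R|\geq d+1$.

For (a), choose $h\notin R$. By Claim \ref{claim:cut}, the complex $\langle\G\rangle$ is contained in the complex of faces of a tope of a $(d-1)$-arrangement with $|R|$ elements. This is a sphere of dimension $d-2=2j-2$. Theorem \ref{thm:lef} gives $\St(\langle\G\rangle)=0$, and \eqref{eq:lower} gives the assertion.

For (b), write $\St_T=\St(\langle\G_T\rangle)$. We show that for every set $\mathcal F$ of topes that restrict to $t$, the sum of the spaces $\St_T$ with $T\in\mathcal F$ is direct. We use induction on $|\mathcal F|$. If $|\mathcal F|\geq2$, some element $h\notin R$ splits $\mathcal F$ into non-empty parts $\mathcal F^+$ and $\mathcal F^-$ according to the sign at $h$. Put
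\[
\Delta^{\pm}=\bigcup_{T\in\mathcal F^\pm}\langle\G_T\rangle .
\]
The sum over $\mathcal F^\pm$ is direct by induction, and it is contained in $\St(\Delta^\pm)$. Every member of $\Delta^+\cap\Delta^-$ is a face of a tope in $\mathcal F^+$ and of a tope in $\mathcal F^-$. By Claim \ref{claim:cut}, it is a face of $t$ in $(\M|(R\cup h))/h$. So $\Delta^+\cap\Delta^-$ is contained in a single $(2j-2)$-sphere, and Theorem \ref{thm:lef} gives $\St(\Delta^+)\cap\St(\Delta^-)=0$. This completes the induction.

All the spaces $\St_T$ lie in $\St(K(t))$, where $K(t)$ is taken in $\M|R$. Since $K(t)$ is pure, every monomial of degree $j$ in its face ring has its support inside a face with $j$ elements. Hence $\dim\St(K(t))\leq4^j\varphi_j(t)$. Now (b) follows from \eqref{eq:lower}.
\end{proof}

\noindent
\textbf{Cores:}
Let $T$ be a tope and let $\mu$ be a positive integer. Call a family of $j$-element faces of $T$ \emph{$\mu$-dense} if every set in its shadow is contained in at least $\mu$ of its members. A union of $\mu$-dense families is $\mu$-dense. So there is a largest one, the \emph{$\mu$-core} $\Gamma_\mu(T)$. The cores decrease with $\mu$, the core $\Gamma_1(T)$ consists of all $j$-element faces, and $\Gamma_\mu(T)=\emptyset$ for $\mu>|U|$.

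\begin{claim}\label{claim:core}
We have $|\partial\Gamma_\mu(T)|\leq\frac{j}{\mu}|\Gamma_\mu(T)|$ and $|\Gamma_1(T)\setminus\Gamma_\mu(T)|\leq\mu\,\varphi_{j-1}(T)$.
\end{claim}
\begin{proof}
The first inequality is double counting. For the second, start with $\Gamma_1(T)$. As long as some $(j-1)$-set lies in at least one but in fewer than $\mu$ of the remaining members, remove these members. No member of $\Gamma_\mu(T)$ is ever removed, and the final family is $\mu$-dense, so it equals $\Gamma_\mu(T)$. Each step uses a new $(j-1)$-element face of $T$.
\end{proof}

\section{Main result}\label{sec:res}

We can now determine the order of the sum of squares.

\begin{thm}\label{thm:main}
For every fixed $d\geq1$, every uniform OM $\M$ of rank $d+1$ on $n$ elements satisfies
\[
\sum_{T\in\T(\M)}\varphi(T)^2=O(n^d).
\]
\end{thm}

The theorem is obtained from Lemmas \ref{lem:compress} and \ref{lem:short} and the two propositions below, by induction on $d$. Only even dimensions $d=2j$ need a new argument. There we divide the $j$-element faces of each tope into the layers $\Gamma_\mu(T)\setminus\Gamma_{2\mu}(T)$, where $\mu$ is a power of two. A bound of $O(n^d)$ for each layer would again lose logarithmic factors. Proposition \ref{prop:layer} gives a bound that decays polynomially as $\mu$ moves away from $1$ and from $n$.

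To obtain the decay, we group the topes by their restriction to a sample that is slightly sparser than $1/\mu$. A face of a core that belongs to only one core in its group identifies its tope within the group, and such faces are counted by Lemma \ref{lem:short}. The remaining faces are counted by Lemma \ref{lem:indep}(a), once we know that the groups do not carry too much weight. That is the content of Proposition \ref{prop:group}.

In both propositions $d=2j$, the constant $\kappa$ is as in Section \ref{sec:stress}, and $\M$ is a $d$-arrangement with $n\geq d+1$ elements.

\begin{prop}\label{prop:group}
Let $\mu\geq2\kappa j$ be an integer, let $p=2\kappa j/\mu$, and let $1/n\leq q\leq p$. For a $q$-sample $Q$ and a tope $t$ of $\M|Q$, put
\[
W(t)=\sum_{T\,:\,T|Q=t}|\Gamma_\mu(T)|.
\]
Then
\[
\E\sum_{t\in\T(\M|Q)}W(t)^2=O\big(z_d(n)\,(p/q)^d\,n^d\big).
\]
\end{prop}
\begin{proof}
Fix $Q$ and $t$ for the moment, and draw a $p$-sample $R$. Let $\G_T$ consist of the members of $\Gamma_\mu(T)$ that are contained in $R$. Every member of $\partial\G_T$ is a member of $\partial\Gamma_\mu(T)$ contained in $R$. By Claim \ref{claim:core} and the choice of $p$,
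\begin{equation}\label{eq:survive}
\E_R\big(|\G_T|-\kappa|\partial\G_T|\big)\geq p^j|\Gamma_\mu(T)|-\kappa p^{j-1}\frac{j}{\mu}|\Gamma_\mu(T)|=\frac{p^j}{2}|\Gamma_\mu(T)|.
\end{equation}

We claim that, for every outcome $R$,
\begin{equation}\label{eq:vertices}
\sum_{T\,:\,T|Q=t}\big(|\G_T|-\kappa|\partial\G_T|\big)\leq8^d\,\big|\{X\text{ a vertex of }\M\mid X^0\subseteq Q\cup R,\ X|Q\leq t\}\big|.
\end{equation}
Apply Lemma \ref{lem:indep}(b) to the set $Q\cup R$ and to each tope $s$ of $\M|(Q\cup R)$ with $s|Q=t$. If $|Q\cup R|\leq d$, the left side of \eqref{eq:vertices} is not positive. Otherwise, by \eqref{eq:pure}, it is at most $\sum_s4^j\varphi_j(s)\leq4^d\sum_s\varphi_d(s)$. A vertex below $s$ is the restriction of a vertex $X$ of $\M$ with $X^0\subseteq Q\cup R$ and $X|Q\leq t$. Each such restriction lies below $2^d$ topes. This proves \eqref{eq:vertices}.

Taking the expectation of \eqref{eq:vertices} over $R$ and using \eqref{eq:survive}, we get
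\[
W(t)\leq2\cdot8^d\,p^{-j}\sum_{X\,:\,X|Q\leq t}p^{|X^0\setminus Q|}.
\]
We square this inequality and sum over $t$. Two vertices $X,Y$ satisfy $X|Q\leq t$ and $Y|Q\leq t$ for at most $2^d$ topes $t$, and for none if $Q$ meets $\Sep(X,Y)$. Since $p\leq1$, it follows that
\[
\sum_tW(t)^2=O\Big(p^{-d}\sum_{X,Y\,:\,\Sep(X,Y)\cap Q=\emptyset}p^{|(X^0\cup Y^0)\setminus Q|}\Big).
\]

Now let $Q$ be random. Write $u=u(X,Y)$, and recall that $X^0\cup Y^0$ and $\Sep(X,Y)$ are disjoint. The expected contribution of the pair $X,Y$ to the last sum is
\[
\big(q+(1-q)p\big)^{u}(1-q)^{|\Sep(X,Y)|}\leq\Big(\frac{2p}{q}\Big)^{2d}q^{u}(1-q)^{|\Sep(X,Y)|},
\]
because $q\leq p$ and $u\leq2d$. By Lemma \ref{lem:sample} and $qn\geq1$,
\[
\E\sum_tW(t)^2=O\big(p^{-d}(p/q)^{2d}z_d(n)(qn)^d\big)=O\big(z_d(n)(p/q)^dn^d\big).\qedhere
\]
\end{proof}

For a tope $T$, let $\lambda_\mu(T)=|\Gamma_\mu(T)\setminus\Gamma_{2\mu}(T)|$ be the size of its layer at density $\mu$.

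\begin{prop}\label{prop:layer}
Assume that $z_{d-1}$ is bounded. For every integer $\mu$ with $2\kappa j\leq\mu\leq n$,
\[
\sum_{T\in\T(\M)}\lambda_\mu(T)^2=O\Big(n^d\Big(\mu^{-1/(2d)}+\frac{\mu}{n}+z_d(n)\,\mu^{-1/2}\Big)\Big).
\]
\end{prop}
\begin{proof}
Put $p=2\kappa j/\mu$ and $q=\max(\mu^{-1-1/(2d)},1/n)$. Then $1/n\leq q\leq1/\mu\leq p$, and $(p/q)^d=O(\mu^{1/2})$. Let $Q$ be a $q$-sample.

Call a face $F\in\Gamma_\mu(T)$ \emph{shared} if there is a tope $T'\neq T$ that agrees with $T$ on $Q\cup F$ and has $F\in\Gamma_\mu(T')$. Otherwise call it \emph{private}. Let $\sigma(T)$ and $\rho(T)$ be the numbers of shared and of private faces in $\Gamma_\mu(T)$. Then $\lambda_\mu(T)\leq|\Gamma_\mu(T)|=\rho(T)+\sigma(T)$. Moreover, $\lambda_\mu(T)\leq2\mu\,\varphi_{j-1}(T)$ by Claim \ref{claim:core}. Hence, for every outcome $Q$,
\begin{equation}\label{eq:split}
\sum_T\lambda_\mu(T)^2\leq2\mu\sum_T\varphi_{j-1}(T)\rho(T)+\sum_T|\Gamma_\mu(T)|\,\sigma(T).
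\end{equation}
We bound the expectations of the two terms.

\begin{enumerate}[(i)]
\item \emph{Private faces.} The sum $\sum_T\varphi_{j-1}(T)\rho(T)$ counts the triples $(T,F,F')$ in which $F$ is private and $F'$ is a face of $T$ with $j-1$ elements. Since $F$ is private, such a triple is determined by $F$, $F'$ and the restriction of $T$ to $Q\cup F\cup F'$. For a set $V\supseteq F\cup F'$, let $N_{F,F'}(V)$ be the number of topes of $\M|V$ that have both $F$ and $F'$ as faces. Then
\[
\sum_T\varphi_{j-1}(T)\rho(T)\leq\sum_{|F|=j,\ |F'|=j-1}N_{F,F'}(Q\cup F\cup F').
\]
The set $Q\cup F\cup F'$ is distributed as $Q$ conditioned on the event $F\cup F'\subseteq Q$, and this event has probability at least $q^{d-1}$. So the expectation of the right side is at most $q^{-(d-1)}\,\E\,P_{j,j-1}(\M|Q)$. By Lemma \ref{lem:short} and \eqref{eq:moment}, this is $O(q^{-(d-1)}(qn)^d)=O(qn^d)$. The first term of \eqref{eq:split} therefore has expectation
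\[
O(\mu qn^d)=O\big(n^d(\mu^{-1/(2d)}+\mu/n)\big).
\]

\item \emph{Shared faces.} Let $T\neq T'$ be topes with $T|Q=T'|Q=t$. Let $\G$ consist of the sets in $\Gamma_\mu(T)\cap\Gamma_\mu(T')$ on which $T$ and $T'$ agree. By Lemma \ref{lem:indep}(a) and Claim \ref{claim:core},
\[
|\G|\leq\kappa|\partial\G|\leq\kappa|\partial\Gamma_\mu(T')|\leq\frac{\kappa j}{\mu}|\Gamma_\mu(T')|.
\]
Every shared face of $T$ belongs to $\G$ for some $T'$. Summing over $T'$ gives $\sigma(T)\leq\frac{\kappa j}{\mu}W(t)$, with $W$ as in Proposition \ref{prop:group}. Consequently,
\[
\sum_T|\Gamma_\mu(T)|\,\sigma(T)\leq\frac{\kappa j}{\mu}\sum_tW(t)^2 .
\]
By Proposition \ref{prop:group}, the expectation of the right side is $O(z_d(n)\mu^{-1/2}n^d)$.
\end{enumerate}

The left side of \eqref{eq:split} does not depend on $Q$, so the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
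We show by induction on $d$ that $z_d$ is bounded. A $1$-arrangement with $n\geq2$ elements has $2n$ topes, each with three faces. Let $d\geq2$ and assume that $z_{d-1}$ is bounded. Let $\M$ be a $d$-arrangement with $n\geq d+1$ elements, and put $j=\lfloor d/2\rfloor$. By Lemma \ref{lem:compress},
\[
\sum_T\varphi(T)^2=O\big(P_{j,j}(\M)\big).
\]
If $d$ is odd, then $2j=d-1$ and Lemma \ref{lem:short} completes the step.

Let $d=2j$, and let $\mu_0\geq2\kappa j$ be a power of two, to be chosen below. By Claim \ref{claim:core},
\[
\varphi_j(T)\leq\mu_0\,\varphi_{j-1}(T)+\sum_\mu\lambda_\mu(T),
\]
where $\mu$ runs through the powers of two with $\mu_0\leq\mu\leq n$. We apply the triangle inequality for the Euclidean norm on functions on $\T(\M)$. Lemma \ref{lem:short} bounds the norm of $\varphi_{j-1}$, and Proposition \ref{prop:layer} bounds the norm of each $\lambda_\mu$. This gives
\[
Z_d(n)^{1/2}\leq A\,n^{d/2}\Big(\mu_0+\sum_\mu\big(\mu^{-1/(4d)}+(\mu/n)^{1/2}+z_d(n)^{1/2}\mu^{-1/4}\big)\Big),
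\]
with a constant $A$ that depends on $d$ but not on $n$ or $\mu_0$.

The sums of $\mu^{-1/(4d)}$ and of $(\mu/n)^{1/2}$ are geometric, and they are bounded independently of $n$. Choose $\mu_0$, depending on $d$ only, so large that $A\sum_{i\geq0}(2^i\mu_0)^{-1/4}\leq\frac12$. Then there is a constant $A'$ with
\[
Z_d(n)^{1/2}\leq(n+1)^{d/2}\big(A'+\tfrac12z_d(n)^{1/2}\big)
\]
for all $n\geq d+1$. After enlarging $A'$, this holds for all $n\geq0$. Since $z_d$ is non-decreasing, we can apply it to every $m\leq n$ and obtain $z_d(n)^{1/2}\leq A'+\frac12z_d(n)^{1/2}$. As $z_d(n)$ is finite, $z_d(n)\leq4(A')^2$.
\end{proof}

\subsection*{Hyperplane arrangements, many cells, and Hamming balls}

Theorem \ref{thm:main} is stated for uniform OMs, that is, for simple arrangements of pseudo-spheres. For real hyperplanes, no assumption of general position is needed.

\begin{cor}\label{cor:real}
Every arrangement of $n\geq1$ hyperplanes in $\R^d$ satisfies $\sum_C|C|^2=O(n^d)$.
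\end{cor}
\begin{proof}
First add the $d$ coordinate hyperplanes. A cell $C$ is cut into at most $2^d$ cells $C_i$. The relative interior of every face of $C$ contains the relative interior of a face of some $C_i$. Hence $|C|\leq\sum_i|C_i|$ and $|C|^2\leq2^d\sum_i|C_i|^2$, and it is enough to treat the enlarged arrangement.

Homogenize it and add the hyperplane at infinity. We obtain at most $n+d+1$ linear forms that span the dual of $\R^{d+1}$. The closed cone over a cell $C$ is pointed, and a bounded cross-section of it is a $d$-polytope with at least $|C|$ non-empty faces.

Now perturb the forms slightly into general position, so that they define a uniform OM of rank $d+1$. The sign vector of each cell remains a tope, and its cross-section moves only slightly in the Hausdorff metric. The number of faces of each dimension of a polytope is lower semicontinuous in this metric \cite{EGK}. So for a small enough perturbation, distinct cells $C$ give distinct topes $T$ with $|C|\leq\varphi(T)$. Theorem \ref{thm:main} applies.
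\end{proof}

The bound is attained by every generic arrangement, since it has $\Theta(n^d)$ cells. The Cauchy--Schwarz inequality turns it into a bound for any given number of cells.

\begin{cor}\label{cor:many}
Any $m$ distinct cells in an arrangement of $n$ hyperplanes in $\R^d$ have total complexity $O(m^{1/2}n^{d/2})$. The same holds for $m$ topes of a uniform OM of rank $d+1$.
\end{cor}

For real hyperplanes this matches the bound of \cite{AS} when $d\in\{4,5\}$, and improves it for all $d\geq6$. The example in Section \ref{sec:intro} shows that it is tight for $m=\Theta(n^{d-2i})$, $0\leq i\leq d/2$. We do not claim that it is tight for other values of $m$.

Finally, we return to the view of topes as a concept class in the hypercube $\{+,-\}^U$.

\begin{cor}\label{cor:balls}
Let $\M$ be a uniform OM of rank $d+1$ on $n$ elements, and let $1\leq k\leq n$. There are $O(k^dn^d)$ pairs of topes at Hamming distance at most $k$. Thus a ball of radius $k$ around a tope contains $O(k^d)$ topes on average.
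\end{cor}
\begin{proof}
Apply Lemma \ref{lem:sample} with $q=1/(k+1)$, using that $z_d$ is bounded. A pair of vertices with $|\Sep(X,Y)|\leq k$ contributes at least $(k+1)^{-2d}/3$ to the sum. Hence there are $O(k^{2d}(n/k)^d)=O(k^dn^d)$ such pairs. Choose one vertex below each tope. Topes at distance at most $k$ then give vertices with $|\Sep(X,Y)|\leq k$, and each vertex is chosen at most $2^d$ times. The last assertion holds because $\M$ has $2\sum_{i\leq d}\binom{n-1}{i}=\Theta(n^d)$ topes.
\end{proof}

So, on average, the topes of a uniform OM are spread like the points of a $d$-dimensional grid. This is not a consequence of bounded VC-dimension, even for maximum classes. The class of all subsets of $U$ with at most $d$ elements also has $\Theta(n^d)$ concepts, but $\Theta(n^{d+1})$ pairs of them are at distance two.

\end{document}
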